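\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\spl}{\mathfrak{sp}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}

\title[Galois obstructions and the normalizer]
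{All Galois obstructions and the normalizer of the Johnson image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a closed formula for the Galois obstructions in the Johnson cokernel, in every degree and every genus $g\ge2$, and compute their Enomoto-Satoh traces. We also determine the normalizer of the Johnson image. In degree $2\ell$ and genus $g\ge\ell+3$, its quotient by the Johnson image is the weight $\ell$ part of the Grothendieck-Teichm\"uller Lie algebra. For the stabilized Johnson image the same holds for all $g\ge 2$. The case of degree $6$ is due to Morita, Sakasai and Suzuki.
\end{abstract}

\maketitle

\section{Introduction}

Write $\mathcal M_{g,1}$ for the mapping class group of a compact oriented surface of genus $g$ with connected boundary, and $H=H_g$ for the first rational homology group of the surface. Fix a symplectic basis $x_1,y_1,\dots,x_g,y_g$ with $x_i\cdot y_i=1$. In the free Lie algebra $\LL(H)$ put $\omega_i=[x_i,y_i]$ and $\omega=\omega_1+\dots+\omega_g$. The derivations of positive degree that kill $\omega$ form a graded Lie algebra $\h_g=\bigoplus_{k\ge1}\h_g(k)$.

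The homomorphisms of Johnson \cite{j} and Morita \cite{morita93} embed the rational graded Lie algebra of the Johnson filtration of $\mathcal M_{g,1}$ in $\h_g$. For $g\ge2$ we denote their image, the \emph{Johnson image}, by $\m_g$, and we put $\g_g=\spl(H)\ltimes\m_g$. Hain \cite{haint} proved that $\m_g$ is generated in degree $1$ when $g\ge3$. For large $g$, Felder, Naef and Willwacher \cite{FNW,NW} described it by graph cohomology.

Part of the cokernel $\h_g/\m_g$ has an arithmetic origin. This was predicted by Oda and established by Nakamura \cite{nakamura}, Matsumoto \cite{matsumoto} and Takao \cite{takao}. Combining their work with Brown's theorem \cite{brown}, Hain \cite{hain} obtained an injection
\[
\hat\tau\colon\ \mathfrak k=\LL(\sigma_3,\sigma_5,\dots)\longrightarrow\NN_g/\m_g,
\qquad
\NN_g=\{D\in\h_g\mid [D,\g_g]\subset\m_g\},
\]
where $\mathfrak k$ is the motivic Lie algebra and $\sigma_\ell$ has degree $2\ell$. The elements of the image are the \emph{Galois obstructions}, and $\NN_g$ is the \emph{normalizer} of the Johnson image. Two problems arise.
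\begin{itemize}
\item[(1)] Write down the Galois obstructions.
\item[(2)] Determine the normalizer.
\end{itemize}
Morita, Sakasai and Suzuki \cite{mss} solved both in degree $6$, for every $g\ge2$, building on \cite{mss4} and on machine computation. They found an explicit generator $\sigma_3(g)$ of $\NN_g(6)/\m_g(6)\cong\Q$, and evaluated the Enomoto-Satoh trace \cite{es} on it.

In this paper we solve (1) in every degree for every $g\ge2$. We solve (2) in degree $2\ell$ for $g\ge\ell+3$, and for every $g\ge2$ up to elements that enter the Johnson image when the genus is increased. The answer is Drinfeld's Lie algebra $\grt$. No computer is used.

Several ingredients come from earlier work. That the Galois action is glued from pairs of pants is due to Ihara and Nakamura \cite{in}; see also \cite{hain}, and \cite{lns} for the action of the profinite Grothendieck-Teichm\"uller group on $\widehat{\mathcal M}_{g,1}$. The genus one case of our formula goes back to Enriquez \cite{enriquez} and Hain-Matsumoto \cite{hma}. Alekseev, Kawazumi, Kuno and Naef \cite{akkn} glue in the same way for the Kashiwara-Vergne problem. Our way of producing an element of $\grt$ is modeled on Ihara's stable derivation algebra \cite{ihara} and on Alekseev-Torossian \cite{at}. Our criterion for the stable Johnson image is akin to Felder's description \cite{felder} of graph cohomology by configurations of two points.

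\section{Statement of the main results}

For a vector space $V$, let $\TT(V)$ be the target of the universal symmetric invariant bilinear form on $\LL(V)$. Thus $(u,v)=(v,u)$ and $([u,v],w)=(u,[v,w])$. We call its elements \emph{trees} with legs in $V$. For a basis vector $e$, the derivative $\partial_eF\in\LL(V)$ of a tree $F$ is the sum, over the legs labeled $e$, of the Lie words obtained by taking that leg as the root. The map $F\mapsto\sum_e e\otimes\partial_eF$ identifies $\TT(V)$ with the kernel of the bracket $V\otimes\LL(V)\to\LL(V)$ \cite{drinfeld,kontsevich}. In particular $\TT(H)=\spl(H)\oplus\h_g$, and trees with $k+2$ legs have degree $k$.

Let $\grt(\ell)$, $\ell\ge3$, be the space of Lie polynomials $\psi(p,q)$ of degree $\ell$ satisfying
\[
\psi(p,q)+\psi(q,p)=0,\qquad \psi(p,q)+\psi(q,-p-q)+\psi(-p-q,p)=0
\]
and Drinfeld's pentagon equation \cite{drinfeld}. We put $\grt(\ell)=0$ for $\ell\le2$. To $\psi\in\grt(\ell)$ we attach the tree
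\[
\Psi(p,q)=\frac1{\ell+1}\Big\{\big(p,\psi(-p-q,p)\big)+\big(q,\psi(-p-q,q)\big)\Big\}.
\]
In the completed free Lie algebra on $x_i,y_i$ put
\[
t_i=\frac{\ad y_i}{e^{\ad y_i}-1}\,x_i,\qquad t_i'=-e^{\ad y_i}t_i,
\qquad\text{so that}\quad t_i+t_i'=\omega_i.
\]
Let $\zeta_i\in\h_g(2\ell)$ be the component of degree $2\ell$ of $\Psi(t_i,t_i')$, and define
\begin{equation}\label{eq:main}
\sigma_\psi(g)=\sum_{i=1}^g\zeta_i+\sum_{i=2}^g\Psi(\omega_1+\dots+\omega_{i-1},\,\omega_i)\ \in\h_g(2\ell).
\end{equation}
Finally, let $\kappa\mapsto\psi_\kappa$ be the usual embedding $\mathfrak k\to\grt$, given by the action on $\mathbb P^1\setminus\{0,1,\infty\}$.

\begin{thm}\label{th:galois}
Let $g\ge2$.

\noindent{\rm(i)} The element $\sigma_\psi(g)$ lies in $\NN_g$, and $\psi\mapsto\sigma_\psi(g)$ induces an injective homomorphism of Lie algebras $\grt\to\NN_g/\m_g$.

\noindent{\rm(ii)} For every $\kappa\in\mathfrak k$, the Galois obstruction $\hat\tau(\kappa)$ is represented by $\sigma_{\psi_\kappa}(g)$.
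\end{thm}

An $\Sp$-invariant representative, as in \cite{mss}, is the invariant component of \eqref{eq:main}.

\begin{example}
For $\psi=[p+q,[p,q]]$ we have $\Psi=-\frac12(c,c)$, where $c=[p,q]$. So the first Galois obstruction is
\[
\frac1{12}\sum_{i=1}^g\big(x_i,(\ad\omega_i)^3y_i\big)-\frac12\sum_{i=2}^g\big([\omega_{<i},\omega_i],[\omega_{<i},\omega_i]\big),
\]
where $\omega_{<i}=\omega_1+\dots+\omega_{i-1}$. The second one, of degree $10$, comes from
\[
\Psi=\tfrac12\big\{([p,c],[p,c])+([p,c],[q,c])+([q,c],[q,c])\big\}.
\]
Indeed, up to a scalar this is the only tree with six legs that has the symmetries \eqref{eq:sym} below.
\end{example}

In odd degrees $\h_g$ has no $\Sp$-invariants, so $\NN_g$ and $\m_g$ agree there. To state the result in even degrees, define the \emph{stable Johnson image} by $\m_g^\st=\bigcup_{G\ge g+1}(\h_g\cap\m_G)$.

\begin{thm}\label{th:normalizer}
Write $\sigma(\ell)=\{\sigma_\psi(g)\mid\psi\in\grt(\ell)\}\cong\grt(\ell)$.

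\noindent{\rm(i)} If $g\ge\ell+3$, then $\NN_g(2\ell)=\m_g(2\ell)\oplus\sigma(\ell)$.

\noindent{\rm(ii)} For all $g\ge2$ and all $\ell$, the normalizer of $\spl(H)\ltimes\m_g^\st$ in $\h_g$ has degree $2\ell$ part $\m_g^\st(2\ell)\oplus\sigma(\ell)$. It contains $\NN_g$, so that
\[
\NN_g(2\ell)=\big(\NN_g(2\ell)\cap\m_g^\st\big)\oplus\sigma(\ell).
\]
\end{thm}

\begin{cor}
Let $g\ge\ell+3$. The Galois obstructions exhaust $\NN_g(2\ell)/\m_g(2\ell)$ if and only if $\mathfrak k\to\grt$ is onto in weight $\ell$.
\end{cor}

Surjectivity in all weights is the Deligne-Drinfeld conjecture. A proof has recently been announced \cite{dd}; we do not use it.

The Enomoto-Satoh trace $ES$ takes values in cyclic words $|w|$ in $H$. We normalize it as the divergence $ES(D)=\sum_e|d_e(De)|$, where $e$ runs over a basis and $w=\sum_e(d_ew)e$ (see \cite[Lemma 8.1]{akkn}).

\begin{thm}\label{th:es}
Let $\lambda$ be the coefficient of $(\ad p)^{\ell-1}q$ in $\psi\in\grt(\ell)$. For all $g\ge1$,
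\[
ES(\sigma_\psi(g))=\frac\lambda\ell\,|\omega^\ell|.
\]
\end{thm}

The non-vanishing of $ES$ on the generators of $\mathfrak k$ was known \cite[Theorem 12.6]{hain}, and the shape of the answer is that of the Duflo term in \cite{akkn}. For $\ell=3$, the two multi-contractions of $|\omega^3|$ used in \cite{mss} are proportional to $(2g)^3-2g$ and $(2g)^2+2g$. This explains the ratio $2g-1$ found there.

Our method is to add a puncture to the surface and to compare derivations with the Lie algebra $\p$ that pushes the puncture around. In \S\ref{sec:trees} we define $\p$. In \S\ref{sec:stable} we show that $D\in\m_g^\st$ if and only if $D$ normalizes $\p$. In \S\ref{sec:construction} we prove that $\sigma_\psi(g)$ normalizes $\p$ after the correction term $\Psi(\omega,z)$ is added. In \S\ref{sec:normalizer} we prove that every element of $\NN_g$ admits such a correction term, and a second puncture then yields the pentagon equation. Theorem \ref{th:galois}(ii) and Theorem \ref{th:es} are proved in \S\ref{sec:galois}.

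\section{Trees and the point-pushing subalgebra}\label{sec:trees}

Let $\SSS_n=\TT(H\oplus\Q z_1\oplus\dots\oplus\Q z_n)$, where $H=0$ is allowed. We give $z_j$ degree $2$, and the degree of a tree is the total degree of its legs minus $2$. A tree $F$ acts on $\LL(H,z_1,\dots,z_n)$ by the derivation
\[
X_Fx_i=-\partial_{y_i}F,\qquad X_Fy_i=\partial_{x_i}F,\qquad X_Fz_j=[z_j,\partial_{z_j}F],
\]
which kills $\omega+\sum z_j$. We often write $Fw$ for $X_Fw$. With $[F,F']=X_F(F')$, the space $\SSS_n$ is a graded Lie algebra \cite{drinfeld,kontsevich,akkn}, and the trees $(z_j,z_j)$ are central. Note that $F$ commutes with every tree whose legs are killed by $X_F$. A hat will denote degree completion.

\begin{lem}\label{lem:subst}
The following substitutions intertwine the derivations $X_F$, and hence preserve brackets.

\noindent{\rm(a)} Replacing a letter $z$ by $0$, by a sum $z'+z''$ of new letters, or by the symplectic element $\omega'$ of a new summand of $H$. Each new generator $v$ is then sent to $[v,\partial_zF]$.

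\noindent{\rm(b)} Replacing $z_1,z_2$ by $t=\frac{B}{e^B-1}a$ and $t'=-e^Bt$, where $a,b$ is a new symplectic pair and $B=\ad b$. The resulting derivation $X$ satisfies $X(e^b)=e^b\eta_1-\eta_2e^b$, where $\eta_j=\partial_{z_j}F$.
\end{lem}

\begin{proof}
Part (a) is the chain rule. In (b) the chain rule gives $Xb=\frac B{1-e^{-B}}(\eta_1-e^{-B}\eta_2)$, which is the formula for $X(e^b)$. Write $Xt=[t,\eta_1]+\rho$. Then $Xt'=[t',\eta_2]-e^B\rho$. Since $t+t'=[a,b]$, and both $X$ and $X_F$ kill the total boundary element, we get $(1-e^B)\rho=0$. So $\rho\in\Q b$. Every term of $\rho$ contains at least two letters other than $b$, whence $\rho=0$.
\end{proof}

We use the following known facts. Let $\bar\g_g$ be the Lie algebra of the Zariski closure of $\mathcal M_{g,1}$ acting on the Malcev Lie algebra of the surface group.

\smallskip
\noindent{\bf(F1)} For $g\ge2$, the associated graded of $\bar\g_g$ is $\g_g$, and $\m_g$ is generated by $\h_g(1)\oplus\h_g(2)$. For $g\ge3$ it is generated by $\h_g(1)$. See \cite{j,morita89,haint,hain}, and \cite{watanabe} for $g=2$.

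\smallskip
\noindent{\bf(F2)} In the de Rham realization at the Tate curve, $\bar\g_1$ is topologically generated by $\mathfrak{sl}_2$ and the trees $\epsilon_n=(x_1,(\ad y_1)^nx_1)$ with $n\ge2$ even \cite{enriquez,hma}. As $\bar\g_1\subset\bar\g_g$, it follows that $\epsilon_n\in\m_g$ for $g\ge2$.

\smallskip
\noindent{\bf(F3)} The map $\psi\mapsto\Psi$ is an injective homomorphism of Lie algebras, $\partial_q\Psi=\psi(-p-q,q)$, and
\begin{equation}\label{eq:cob}
\Psi(q,r)+\Psi(p,q+r)-\Psi(p,q)-\Psi(p+q,r)=\psi\big((p,q),(q,r)\big).
\end{equation}
Here $p,q,r$ are letters of type $z$. The trees $(z_i,z_j)$, $i\ne j$, generate a copy of the infinitesimal pure braid Lie algebra. See \cite[\S\S3, 4]{at}.

\smallskip
The first two equations defining $\grt$ give
\begin{equation}\label{eq:sym}
\Psi(p,q)=\Psi(q,p)=\Psi(-p-q,q).
\end{equation}
The tree $(p,q)+(p,r)+(q,r)$ is central among trees in $p,q,r$. So \eqref{eq:cob} and \eqref{eq:sym} show that
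\begin{equation}\label{eq:move}
\Psi(p,q)+\Psi(p+q,r)\equiv\Psi(q,r)+\Psi(p,q+r)\equiv\Psi(p,r)+\Psi(p+r,q)
\end{equation}
modulo the Lie algebra generated by $(p,r)$ and $(q,r)$.

We also note that, for $g\ge2$,
\begin{equation}\label{eq:gen}
\text{$(x_1,\omega_g)$ generates $\h_g(1)$ and $(\omega_g,\omega_g)$ generates $\h_g(2)$ as $\Sp$-modules.}
\end{equation}
Indeed, both modules are irreducible under $\mathrm{GL}(H)$, and the $\mathrm{GSp}$-orbits of these vectors are Zariski dense in their $\mathrm{GL}$-orbits.

Now take $n=1$ and $z=z_1$. For $u\in H$, the tree $(u,z)$ acts by
\[
v\mapsto(u\cdot v)z\quad(v\in H),\qquad z\mapsto[z,u],\qquad\omega+z\mapsto0.
\]
Define a Lie homomorphism $P\colon\LL(H)\to\SSS_1$ by $P(u)=(u,z)$. The \emph{point-pushing subalgebra} is $\p=P(\LL(H))+\Q(z,z)$. By induction on the length of $w$ and on $n$, we have
\begin{align}
P(w)&=(w,z)+(\text{terms with at least two legs }z),\label{eq:P1}\\
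P([u,v])&=([u,v],z)+(u\cdot v)(z,z)\qquad(u,v\in H),\label{eq:P2}\\
P\big((\ad y_i)^nx_i\big)&=\big((\ad y_i)^nx_i,z\big)-\big((\ad y_i)^{n-1}z,z\big)\qquad(n\ge1).\label{eq:P3}
\end{align}
The last tree in \eqref{eq:P3} vanishes for even $n$. Hence $(\omega_i,z)\in\p$, and $(t_i,z),(t_i',z)\in\hat\p$.

Let $\rr_g=\{D\in\h_g\mid[D,\p]\subset\p\}$. This is a graded Lie subalgebra and an $\Sp$-submodule. By \eqref{eq:P1}, each $E\in\spl(H)\oplus\rr_g$ satisfies
\begin{equation}\label{eq:equiv}
[E,Pw]\equiv P(Ew)\pmod{\Q(z,z)}.
\end{equation}
This is an equality in degrees other than $2$. So an element $D$ of degree at least $2$ lies in $\rr_g$ if and only if
\begin{equation}\label{eq:crit}
P(Du)=(Du,z)\quad\text{for all }u\in H.
\end{equation}

\begin{lem}\label{lem:mr}
We have $\rr_G\cap\h_g=\rr_g$ for $G\ge g$, and $\m_g\subset\rr_g$ for $g\ge2$.
\end{lem}

\begin{proof}
By \eqref{eq:P2}, $\h_g(1)\subset\rr_g$. The first claim now follows from \eqref{eq:crit}. For the second, by (F1) and \eqref{eq:gen} it suffices to treat $(\omega_g,\omega_g)$. This tree commutes with $(u,z)$ for $u\in H_{g-1}$. For $u=x_g,y_g$, the tree $(u,z)$ commutes with $(\omega_g+z,\omega_g+z)$, which is congruent to $(\omega_g,\omega_g)$ modulo $\p$.
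\end{proof}

\section{The stable Johnson image}\label{sec:stable}

The key observation is that the puncture can be replaced by one foot of a new handle. Let $g\ge1$, $a=x_{g+1}$, $b=y_{g+1}$ and $t=t_{g+1}$. By Lemma \ref{lem:subst}, the substitution $z\mapsto t$ is a Lie homomorphism $\nu$ on $\SSS_1$.

\begin{prop}\label{prop:handle}
We have $\nu(\p)\subset\hat\g_{g+1}$. Moreover $[\spl(H_{g+1}),D]\subset\m_{g+1}$ for every $D\in\rr_g$. In particular, $D\in\m_{g+1}$ if $D$ has odd degree, or is a weight vector of nonzero weight.
\end{prop}

\begin{proof}
For $u\in H_g$, the tree $(u,t)$ is a series in $(u,a)\in\spl$, $(u,Ba)\in\h_{g+1}(1)$, and the trees $(u,B^na)$ with $n\ge2$ even. The tree $(t,t)$ is a series in the trees $(a,B^na)$ with $n$ even. Since $[(u,b),(a,B^na)]=-2(u,B^na)$ for even $n$, the first claim follows from (F2).

Let $D\in\rr_g(k)$. We may assume $k\ge3$. By \eqref{eq:crit}, $(Du,t)=\nu P(Du)$ lies in $\hat\g_{g+1}$. Its term of lowest degree is $(Du,a)=[D,(u,a)]$, which therefore lies in $\m_{g+1}$. Applying $\mathrm{SL}_2$ to the new handle, we also get $[D,(u,b)]\in\m_{g+1}$. The trees $(u,a)$ and $(u,b)$ generate $\spl(H_{g+1})$.
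\end{proof}

To deal with invariant vectors we need graph cohomology. Fix $k\ge2$, and let $C_g$ be the weight $k$ part of the complex $\mathsf{GC}_{(g),1}$ of \cite{FNW}. It is a finite dimensional complex of $\Sp$-modules, filtered by the subcomplexes $C_g^{\ge j}$ of loop order at least $j$, and $C_g\subset C_G$ for $g\le G$. It has the following properties (\cite{FNW}; see \cite[\S\S2, 3]{NW} for these formulations).
\begin{itemize}
\item[(a)] $\gr^jC_g=K_j\otimes_{\mathfrak S_n}H_g^{\otimes n}$, where $n=k+2-2j$ and the complex $K_j$ does not depend on $g$.
\item[(b)] $H^0(\gr^0C_g)=\h_g(k)$, and $H^0(\gr^jC_g)=0$ for $j\ge1$.
\item[(c)] If $g\ge3k$, the image of $H^0(C_g)$ in $\h_g(k)$ is $\m_g(k)$.
\end{itemize}
When $n=0$, the complex $K_j$ is the $j$-loop part of Kontsevich's complex $\mathsf{GC}_2$, with degrees raised by $3$. Willwacher \cite{willwacher} proved that $\mathsf{GC}_2$ has no cohomology in negative degrees. Hence:
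\begin{itemize}
\item[(d)] $H^1(K_j)=0$ if $n=0$.
\end{itemize}

\begin{thm}\label{th:stable}
We have $\m_g^\st=\rr_g$ for all $g\ge1$. Thus \eqref{eq:crit} characterizes the stable Johnson image in degrees at least $2$.
\end{thm}

\begin{proof}
Lemma \ref{lem:mr} gives $\m_g^\st\subset\rr_g$. Conversely let $D\in\rr_g(k)$, where we may assume $k\ge2$, and take $G\ge\max(3k,g+1)$. Consider the image $\partial D\in H^1(C_g^{\ge1})$ of $D$ under the connecting map. By (b), the groups $H^1(C_g^{\ge j})$ filter $H^1(C_g^{\ge1})$, and the successive quotients embed in $H^1(\gr^jC_g)$. The same holds in genus $G$.

Suppose that $\partial D\ne0$, with leading term $c\in H^1(\gr^jC_g)$. By (a), $c$ remains nonzero in genus $G$, so it is the leading term there too. By (c) and Proposition \ref{prop:handle}, applied to $D\in\rr_{G-1}$, the class $c$ is $\Sp(H_G)$-invariant. But $c$ only involves the proper subspace $H_g$, whose $\Sp(H_G)$-translates have zero intersection. This forces $n=0$, contrary to (d). So $\partial D=0$, and $D\in\m_G$ by (c).
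\end{proof}

\begin{prop}\label{prop:range}
If $g\ge\ell+3$, then $\rr_g(2\ell)^{\Sp}\subset\m_g$.
\end{prop}

\begin{proof}
We use a fact from invariant theory. Let $V'\subset V$ be symplectic spaces. The projection onto $\Sp(V)$-invariants restricts to an injection
\[
(V'^{\otimes n})^{\Sp(V')}\longrightarrow(V^{\otimes n})^{\Sp(V)},
\]
because it preserves all multi-contractions, and these separate invariant tensors. It is bijective if $n\le\dim V'+1$, since chord diagrams then give bases of both sides.

We may assume $\ell\ge2$. Let $D\in\rr_g(2\ell)^\Sp$, and choose $G>g$ with $D\in\m_G$. Let $\pi$ be the projection onto $\Sp(H_G)$-invariants and put $E=(x_1,\omega_2)$. By (F1) and \eqref{eq:gen}, $\pi D=\pi[E,F]$ for some $F\in\m_G(2\ell-1)$.

Let $K$ and $K'$ be the symplectic groups of the handles $3,\dots,G$ and $3,\dots,\ell+2$, and let $\pi_K$ be the projection onto $K$-invariants. As $K$ fixes $E$, we may assume that $F$ is $K$-invariant. Apply the above fact to those tensor factors of $F$ that lie in the handles $3,\dots,G$. We obtain a $K'$-invariant tensor $F'\in H_{\ell+2}^{\otimes(2\ell+1)}$ with $\pi_KF'=F$.

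By \eqref{eq:crit}, the subspace $\rr(2\ell-1)\subset H^{\otimes(2\ell+1)}$ is the kernel of a map $\Lambda$ built from permutations and contractions, by a formula independent of the genus. The tensor $\Lambda F'$ is $K'$-invariant and $\pi_K\Lambda F'=\Lambda F=0$. So $\Lambda F'=0$, that is, $F'\in\rr_{\ell+2}$. As $F'$ has odd degree, Proposition \ref{prop:handle} gives $F'\in\m_{\ell+3}\subset\m_g$.

Let $D'\in\m_g$ be the $\Sp(H_g)$-invariant component of $[E,F']$. Then $\pi D'=\pi[E,F]=\pi D$, and so $D=D'$.
\end{proof}

\section{Construction of normalizing elements}\label{sec:construction}

Let $\Psi$ be a tree in two letters with $\ell+1\ge3$ legs. Every term of $\Psi$ contains each letter at least twice. We say that $D\in\h_g(2\ell)$ is \emph{of type $\Psi$} if $D+\Psi(\omega,z)$ normalizes $\p$. By \eqref{eq:P1} this means that
\begin{equation}\label{eq:type}
[D+\Psi(\omega,z),Pw]=P(Dw)\qquad(w\in\LL(H)).
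\end{equation}
In this section $\Psi$ is attached to some $\psi\in\grt(\ell)$.

\begin{lem}\label{lem:genus1}
In genus one, $\zeta_1$ is of type $\Psi$. The other homogeneous components of $\Psi(t_1,t_1')$ lie in $\m_2$.
\end{lem}

\begin{proof}
Write $a,b,t,t'$ for $x_1,y_1,t_1,t_1'$. By \eqref{eq:move}, the three trees
\begin{gather*}
Z=\Psi(t,t')+\Psi(\omega,z),\\
Z_0=\Psi(t,z)+\Psi(t+z,t'),\qquad Z_1=\Psi(t',z)+\Psi(t,t'+z)
\end{gather*}
are congruent modulo $\hat\p$. Since $Z_0$ commutes with $(t,z)$, and $(t,z)\equiv Pt$ modulo $(z,z)$, we have $[Z,Pt]\in\hat\p$.

Next let $\Phi=\exp X_{(b,z)}$. The derivation $X_{(b,z)}$ sends $b,a,z$ to $0,-z,-Bz$. Hence
\[
\Phi z=e^{-B}z,\qquad\Phi t=t-e^{-B}z,\qquad\Phi t'=t'+z.
\]
A tree is unchanged when $e^B$ is applied to all its legs. So \eqref{eq:sym} gives
\[
\Phi Z_0=\Psi(-t'-z,z)+\Psi(t,t'+z)=Z_1.
\]
Since $\Phi$ preserves $\hat\p$, we get $(\Phi-1)Z\in\hat\p$, and therefore $[Pb,Z]=(\log\Phi)Z\in\hat\p$.

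The elements $t$ and $b$ generate $\hat\LL(a,b)$ topologically. Thus $Z$ normalizes $\hat\p$, and so does each of its homogeneous components. In degree $2\ell$ this is the first claim. For $k\ne2\ell$, the component of degree $k$ lies in $\rr_1$. It has $\ell+1$ legs $a$ and $k+1-\ell$ legs $b$, so its weight is nonzero, and Proposition \ref{prop:handle} applies.
\end{proof}

\begin{lem}\label{lem:glue}
The element $\sigma_\psi(g)$ is of type $\Psi$ for every $g\ge1$.
\end{lem}

\begin{proof}
Let $H=H'\oplus H''$, and let $D',D''$ be of type $\Psi$ on the two summands. It suffices to show that $D=D'+D''+\Psi(\omega',\omega'')$ is of type $\Psi$. By \eqref{eq:move},
\[
D+\Psi(\omega,z)\equiv\{D'+\Psi(\omega',z)\}+\{D''+\Psi(\omega'+z,\omega'')\}\pmod\p.
\]
For $u\in H'$, the first brace maps $(u,z)$ into $\p$ and the second commutes with it. The case $u\in H''$ is symmetric.
\end{proof}

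Put
\[
\hat\sigma_\psi(g)=\sum_{i=1}^g\Psi(t_i,t_i')+\sum_{i=2}^g\Psi(\omega_{<i},\omega_i).
\]
For $g\ge2$, Lemma \ref{lem:genus1} shows that
\begin{equation}\label{eq:hat}
\hat\sigma_\psi(g)\equiv\sigma_\psi(g)\pmod{\hat\m_g}.
\end{equation}

\begin{prop}\label{prop:inN}
For $g\ge2$ we have $\sigma_\psi(g)\in\NN_g$, and the induced map $\grt\to\NN_g/\m_g$ is a homomorphism of Lie algebras.
\end{prop}

\begin{proof}
Write $\sigma=\sigma_\psi(g)$, and let $\mathfrak s$ be the Lie algebra of all $E\in\g_g$ with $[E,\sigma]\in\m_g$. We use the map $\nu$ of \S\ref{sec:stable} for $H_{g-1}\subset H_g$, and write $t=t_g$, $t'=t_g'$, $\omega'=\omega_{<g}$.

By Proposition \ref{prop:handle}, both $(\omega',t)$ and $(\omega',t')=(\omega',\omega_g)-(\omega',t)$ lie in $\hat\g_g$. So Lemma \ref{lem:genus1} and \eqref{eq:move} give
\[
\sigma\equiv\nu\big(\sigma_\psi(g-1)+\Psi(\omega',z)\big)+\Psi(\omega'+t,t')\pmod{\hat\g_g}.
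\]
Let $u\in H_{g-1}$. The last term commutes with $(u,t)$. By Lemma \ref{lem:glue}, the first term maps $(u,t)$ into $\nu(\p)\subset\hat\g_g$. Hence $[(u,t),\sigma]\in\hat\g_g$. The two lowest components show that $(u,x_g)$ and $(u,\omega_g)$ lie in $\mathfrak s$.

The class of $\sigma$ in $\h_g(2\ell)/\m_g(2\ell)$ has weight zero. It is killed by the root vectors $(x_i,x_g)$ and $(y_i,x_g)$, $i<g$, and hence by the opposite root vectors. Together these generate $\spl(H)$, so $\spl(H)\subset\mathfrak s$. Also $(\omega_g,\omega_g)$ commutes with $\sigma$. Now \eqref{eq:gen} and (F1) give $\mathfrak s=\g_g$.

Each summand of $\hat\sigma_\psi(g)$ is a Lie homomorphism in $\psi$, by (F3) and Lemma \ref{lem:subst}. Different summands commute, also for different $\psi$, because one of them kills the legs of the other. So the last claim follows from \eqref{eq:hat}.
\end{proof}

\begin{remark}
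The move \eqref{eq:move} changes \eqref{eq:main} only by brackets of trees $(\omega_i,\omega_j)\in\m_g$. Hence, for a splitting $H_{g+h}=H_g\oplus H_h$ with symplectic elements $\omega'$ and $\omega''$,
\[
\sigma_\psi(g+h)\equiv\sigma_\psi(g)+\sigma_\psi(h)+\Psi(\omega',\omega'')\pmod{\m_{g+h}}.
\]
This answers \cite[Question 7.4]{mss}, which asks how the obstructions of different genera are related.
\end{remark}

\section{Structure of the normalizer}\label{sec:normalizer}

Throughout this section $g\ge2$. We write $T(V)$ for the tensor algebra, and begin with three lemmas on free algebras.

\begin{lem}\label{lem:cent}
Let $s\in\LL(V'')$ be nonzero and homogeneous. Let $\delta$ be the derivation of $T(V'\oplus V'')$ that kills $V'$ and sends $v\in V''$ to $[v,s]$. Then $\ker\delta$ is the subalgebra generated by $V'$ and $s$.
\end{lem}

\begin{proof}
Sorting words by their letters from $V'$, we reduce to the diagonal action of $\ad s$ on $T(V'')^{\otimes m}$. Write $\LL(V'')=\Q s\oplus M$ with $M$ a graded complement. Then $M$ is a $\Q[\ad s]$-submodule. It is torsion free, because the centralizer of $s$ in $\LL(V'')$ is $\Q s$. Being graded and bounded below, it is free. The tensor product of a free module with any module is free. By the Poincar\'e-Birkhoff-Witt theorem, $T(V'')^{\otimes m}$ is therefore the direct sum of $\Q[s]^{\otimes m}$ and a torsion free module.
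\end{proof}

The elements $x_1,y_1,x_2,\omega,z_1,z_2$ generate a free associative algebra. Indeed, in a suitable order their leading words are $x_1,y_1,x_2,y_2x_2,z_1,z_2$, and none of these is a prefix of another. A tree with a leg $z_j$ in every term is determined by its derivative $\partial_{z_j}$. So identities between such trees in these six elements may be read as identities in independent letters. We do this without further comment.

\begin{lem}\label{lem:inv}
Let $n=1$ or $2$. Let $\Theta\colon H\to\SSS_n$ be an $\Sp$-equivariant linear map whose values have a leg $z_n$ in every term. Suppose that $\Theta(x_1)$ commutes with $(\omega-\omega_1,\omega-\omega_1)$. Then $\Theta(u)=(u,\theta(\omega,z_1,\dots,z_n))$ for some Lie polynomial $\theta$.
\end{lem}

\begin{proof}
The operator $\partial_{z_n}$ commutes with $X_E$ for $E\in\SSS_0$. By Lemma \ref{lem:cent} with $s=\omega-\omega_1$, the element $f=\partial_{z_n}\Theta(x_1)$ is a polynomial in $x_1,y_1,\omega$ and the $z_j$. It is killed by $(x_1,x_2)\in\spl(H)$, which sends $y_1$ to $x_2$ and kills $x_1,\omega,z_j$. So $f$ does not involve $y_1$. It has the weight of $x_1$, so it is linear in $x_1$. Being primitive, it is a Lie polynomial in $x_1,\omega,z_j$. This proves the formula for $u=x_1$, and equivariance gives it for all $u$.
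\end{proof}

The next lemma is known (compare \cite{schneps}).

\begin{lem}\label{lem:words}
If $\theta\in\LL(s,z)$ is homogeneous of degree at least $2$ and contains no monomial that begins and ends with $s$, then $\theta\in[z,\LL(s,z)]$.
\end{lem}

\begin{proof}
Put $U=T(s,z)$ and let $Y$ be spanned by the elements $(\ad z)^is$. Lazard elimination gives $U=T(Y)\oplus Uz$ and $\theta\in\LL(Y)$. By assumption $\theta\in zU+Uz$. Projecting to $T(Y)$, we get $\theta=[z,f]$ with $f\in T(Y)$. Now apply the canonical projection $T(Y)\to\LL(Y)$, which commutes with the derivation $\ad z$.
\end{proof}

We shall also use Fox calculus. Let $\theta$ be a Lie polynomial, and let $\alpha=(d_z\theta)z$ be the sum of its monomials ending in $z$. The derivation that sends $z$ to $[z,u]$ and kills the other letters maps $\theta$ to $\ad(\alpha)u$. Moreover $\alpha=0$ only if $\theta$ does not involve $z$.

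\begin{prop}\label{prop:type}
Let $D\in\h_g(2\ell)$, $\ell\ge2$, satisfy $[D,\g_g]\subset\rr_g$. Then $D$ is of type $\Psi$ for a unique tree $\Psi$.
\end{prop}

\begin{proof}
Put $\Theta(w)=P(Dw)-[D,Pw]$. Then
\[
\Theta[w,w']=[\Theta w,Pw']+[Pw,\Theta w'].
\]
For $E\in\g_g$, formula \eqref{eq:equiv} applied to $E$ and then to $[D,E]$ gives
\begin{equation}\label{eq:thetaeq}
\Theta(Ew)-[E,\Theta w]=P([D,E]w)-[[D,E],Pw]=0.
\end{equation}
By Lemma \ref{lem:inv}, $\Theta(u)=(u,\theta)$ for $u\in H$, where $\theta$ is a Lie polynomial of degree $\ell+1$ in $\omega$ and $z$. We regard it as a polynomial in $s=\omega+z$ and $z$.

Take $u=x_1$ and $v=x_2$. The element $E=(y_1,[u,v])\in\h_g(1)$ sends $u$ to $-[u,v]$ and kills $\theta$. So \eqref{eq:thetaeq} gives
\[
\Theta[u,v]=([u,v],\theta)=(v,\ad(\theta)u).
\]
On the other hand, let $\alpha$ be the sum of the monomials of $\theta$ ending in $z$, and $\beta$ the sum of those beginning with $z$. The antipode of $T(s,z)$ sends $\theta$ to $-\theta$, and hence $\alpha$ to $-\beta$. Since $(u,z)$ and $(v,z)$ kill $u$, $v$ and $s$, we get
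\begin{align*}
\Theta[u,v]&=[(u,\theta),(v,z)]+[(u,z),(v,\theta)]\\
&=-(u,\ad(\alpha)v)+(v,\ad(\alpha)u)=(v,\ad(\alpha+\beta)u).
\end{align*}
Hence $\theta=\alpha+\beta$. A monomial $z\cdots z$ is counted twice on the right, and a monomial $s\cdots s$ is not counted. So neither kind occurs in $\theta$. Applying Lemma \ref{lem:words} twice, we can write $\theta=[z,\eta]=-[s,\xi]$. As $[s,\xi]+[z,\eta]=0$, there is a tree $F(s,z)$ with $\partial_zF=\eta$.

For any tree $F(s,z)$ and any $u\in H$ we have
\begin{equation}\label{eq:inner}
[F,(u,z)]=-([z,u],\partial_zF)=(u,[z,\partial_zF]).
\end{equation}
So $\Psi(\omega,z)=F(\omega+z,z)$ satisfies $[\Psi(\omega,z),Pu]=\Theta(u)$, which is \eqref{eq:type}. If $F$ has at least three legs and \eqref{eq:inner} vanishes, then $\partial_zF=0$ and $F=0$. This proves uniqueness.
\end{proof}

\begin{prop}\label{prop:pentagon}
If $D\in\h_g(2\ell)$ is of type $\Psi$, then $D$ normalizes $\spl(H)\oplus\rr_g$, and $\Psi$ is attached to an element of $\grt(\ell)$.
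\end{prop}

\begin{proof}
Put $D_1=D+\Psi(\omega,z_1)$. For $E\in\spl(H)\oplus\rr_g$, the element $[D,E]=[D_1,E]$ normalizes $\p$. This is the first claim. It shows that $D_1$ normalizes the Lie algebra $\mathfrak q=\spl(H)+\rr_g+\p\subset\SSS_1$. A tree in two letters with three legs is zero, so we may assume $\ell\ge3$.

\emph{Step 1: a second puncture.} Define a Lie homomorphism $P_2\colon\LL(H,z_1)\to\SSS_2$ by $P_2(e)=(e,z_2)$ on generators. For all $E\in\mathfrak q$ we have
\[
[E,P_2w]\equiv P_2(Ew)\pmod{\Q(z_2,z_2)}.
\]
It is enough to check this on generators. For $E\in\spl(H)\oplus\rr_g$ it follows from \eqref{eq:equiv}. For $E=(u,z_1)$ it follows from
\begin{align*}
[(u,z_1),(v,z_2)]&=(u\cdot v)(z_1,z_2),\\
[(u,z_1),(z_1,z_2)]&=([z_1,u],z_2)=P_2[z_1,u].
\end{align*}
Put
\[
D_2=D_1+\Psi(\omega+z_1,z_2),\qquad\Theta_2(w)=P_2(D_1w)-[D_2,P_2w].
\]
For $E\in\mathfrak q$ we have $[D_2,E]=[D_1,E]\in\mathfrak q$. So the computation \eqref{eq:thetaeq} gives $\Theta_2(Ew)=[E,\Theta_2w]$.

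By Lemma \ref{lem:inv}, $\Theta_2(u)=(u,\theta_2)$ for $u\in H$, where we regard $\theta_2$ as a Lie polynomial in $s=\omega+z_1$, $z_1$ and $z_2$. The element $E=(x_2,z_1)$ kills $x_1$, so $(x_1,E\theta_2)=0$. By Fox calculus, $\theta_2$ involves only $s$ and $z_2$. Setting $z_1=0$ turns $\Theta_2(u)$ into the difference of the two sides of \eqref{eq:type}. Hence $\theta_2=0$, and $\Theta_2$ vanishes on $H$. Finally $(x_1,z_1)$ sends $y_1$ to $z_1$, so $\Theta_2(z_1)=0$.

\emph{Step 2: reduction to genus zero.} Put $\eta(p,q)=\partial_q\Psi$, write $z_0$ for $\omega$, and let $T_{ij}=(z_i,z_j)$. We have $D_1z_1=[z_1,\eta(z_0,z_1)]$, and $P_2(z_0)\equiv T_{02}$ modulo the center. Also $D$ commutes with $T_{12}$. So the equation $\Theta_2(z_1)=0$ says that
\[
R=\Psi(z_0,z_1)+\Psi(z_0+z_1,z_2)+\eta(T_{02},T_{12})
\]
commutes with $T_{12}$. From now on we treat $z_0$ as an independent letter.

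The tree $T_{12}$ kills $z_0$ and acts on $z_1,z_2$ by $v\mapsto[v,z_1+z_2]$. Applying Lemma \ref{lem:cent} to $\partial_{z_0}R$, we obtain
\[
R=R'(z_0,z_1+z_2)+R''(z_1,z_2).
\]
Setting $z_2=0$ gives $R'=\Psi$, and setting $z_0=0$ gives $R''=\Psi$. Put $\psi(p,q)=\eta(-p-q,q)$. As $T_{01}+T_{02}+T_{12}$ is central, we conclude that
\[
\Psi(z_1,z_2)-\Psi(z_0+z_1,z_2)+\Psi(z_0,z_1+z_2)-\Psi(z_0,z_1)=\psi(T_{01},T_{12}).
\]

\emph{Step 3: the pentagon.} The left side is a simplicial coboundary. So the coboundary of the right side vanishes, which by Lemma \ref{lem:subst}(a) reads
\begin{multline*}
\psi(T_{12},T_{23})+\psi(T_{01}+T_{02},T_{13}+T_{23})+\psi(T_{01},T_{12})\\
=\psi(T_{02}+T_{12},T_{23})+\psi(T_{01},T_{12}+T_{13}).
\end{multline*}
By (F3) this is the pentagon equation. Furusho \cite{furusho} proved that a homogeneous Lie polynomial of degree at least $3$ satisfying the pentagon equation lies in $\grt$. The tree attached to $\psi$ has the same derivative $\partial_q$ as $\Psi$, so it equals $\Psi$.
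\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:normalizer}$ and Theorem $\ref{th:galois}${\rm(i)}]
By (F1) there is nothing to prove for $\ell=1$. Recall that $\m_g^\st=\rr_g$ by Theorem \ref{th:stable}.

Suppose that $D\in\h_g(2\ell)$ lies in $\NN_g$ or normalizes $\spl(H)\oplus\rr_g$. In both cases $[D,\g_g]\subset\rr_g$. By Propositions \ref{prop:type} and \ref{prop:pentagon}, $D$ has a type, attached to some $\psi\in\grt(\ell)$. By Lemma \ref{lem:glue}, $D-\sigma_\psi(g)$ is of type $0$, that is, it lies in $\rr_g$.

Conversely, $\sigma_\psi(g)$ lies in $\NN_g$ by Proposition \ref{prop:inN}, and normalizes $\spl(H)\oplus\rr_g$ by Proposition \ref{prop:pentagon}. By uniqueness of the type, it lies in $\rr_g$ only if $\psi=0$. This proves Theorem \ref{th:normalizer}(ii) and completes the proof of Theorem \ref{th:galois}(i).

Finally let $D\in\NN_g(2\ell)\cap\rr_g$. Its non-trivial isotypical components lie in $\m_g$, because $[\spl(H),D]\subset\m_g$. If $g\ge\ell+3$, its invariant component lies in $\m_g$ by Proposition \ref{prop:range}. This proves Theorem \ref{th:normalizer}(i).
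\end{proof}

\section{Description of the Galois obstructions}\label{sec:galois}

Cut the surface along one non-separating curve in each handle, along the curve bounding each handle, and along the curves enclosing the first $i$ handles. This pants decomposition determines a maximally degenerate stable curve and a first order smoothing of it. Let $\Pi$ be the Malcev Lie algebra of the smoothing, with its limit mixed Hodge structure. We use the following description of $\Pi$. It is needed only for Theorem \ref{th:galois}(ii).

\smallskip
\noindent{\bf(A1)} $\Pi$ is the realization of a pro-object of the category of mixed Tate motives over $\mathbb Z$. It is obtained by van Kampen's theorem from the fundamental groupoids of the pants, each a copy of $\mathbb P^1\setminus\{0,1,\infty\}$ with tangential base points. The Lie algebra $\bar\g_g$ is a subobject of $\operatorname{Der}\Pi$, and $\hat\tau(\kappa)$ is the class modulo $\bar\g_g$ of the derivation $D_\kappa$ by which $\kappa$ acts on $\Pi$. See \cite[Part 3]{hain}, based on \cite{in}.

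\smallskip
\noindent{\bf(A2)} Consider a pair of pants with residues $p$, $q$ and $-p-q$, based at the third puncture. In the de Rham realization, $\kappa$ kills each residue at its own base point. It multiplies the canonical paths to the first two punctures by $\psi_\kappa(-p-q,p)$ and $\psi_\kappa(-p-q,q)$. See \cite{dg}; we fix the overall sign of $\psi_\kappa$ so that $\kappa$ sends $p$ to $[p,\psi_\kappa(-p-q,p)]$.

\smallskip
\noindent{\bf(A3)} The de Rham realization for the $i$-th handle is $\hat\LL(x_i,y_i)$, with motivic grading given by the degree in $x_i$. The two residues at the node are $t_i$ and $t_i'$, and the canonical path through the node is $e^{y_i}$. See \cite{hma}.

\begin{proof}[Proof of Theorem $\ref{th:galois}${\rm(ii)}]
By (A1) and (A3), the de Rham realization of $\Pi$ is $\hat\LL(H)$. The residues $(p,q)$ of the pants are $(t_i,t_i')$ for $1\le i\le g$ and $(\omega_{<i},\omega_i)$ for $2\le i\le g$. Let $\Psi$ be attached to $\psi_\kappa$, so that the two multipliers in (A2) are $\partial_p\Psi$ and $\partial_q\Psi$.

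By the Leibniz rule, $D_\kappa$ is a sum of contributions of the pants. The pair with residues $(\omega_{<i},\omega_i)$ sends a generator $v$ lying beyond its first or second puncture to $[v,\partial_p\Psi]$ or $[v,\partial_q\Psi]$ respectively. The pair with residues $(t_i,t_i')$ sends $t_i$ to $[t_i,\partial_p\Psi]$ and $e^{y_i}$ to $e^{y_i}\partial_p\Psi-\partial_q\Psi\,e^{y_i}$. Each pair kills the remaining generators. These are the formulas of Lemma \ref{lem:subst}, so $D_\kappa=\hat\sigma_{\psi_\kappa}(g)$.

It remains to locate $\bar\g_g$ in these coordinates. Being a subobject, it is graded by the total degree in the $x_i$. By (F2) it contains $\mathfrak{sl}_2$ of each handle. So it is also graded by the difference between the degrees in the $x_i$ and in the $y_i$. Hence it is graded by total degree, and equals $\hat\g_g$ by (F1). The theorem now follows from \eqref{eq:hat}.
\end{proof}

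\begin{proof}[Proof of Theorem $\ref{th:es}$]
Alekseev and Torossian \cite[\S4]{at} proved that the divergence
\[
\dv\Psi=|p\,d_p\partial_p\Psi|+|q\,d_q\partial_q\Psi|
\]
equals $c\,\big(|(p+q)^\ell|-|p^\ell|-|q^\ell|\big)$ for a constant $c$. The part of $\Psi$ of lowest degree in $q$ is a multiple of $(q,(\ad p)^{\ell-1}q)$, which is zero for even $\ell$. So $\lambda=0$ for even $\ell$, and in all cases the part of $\partial_q\Psi$ linear in $q$ is $\lambda(\ad p)^{\ell-1}q$. Comparing coefficients of $|p^{\ell-1}q|$ gives $c=\lambda/\ell$.

Let $H=H'\oplus H''$. The tree $\Psi(\omega',\omega'')$ sends $u\in H'$ to $[u,\partial_p\Psi]$ and $u\in H''$ to $[u,\partial_q\Psi]$. Lie elements of degree at least $2$ vanish as cyclic words. Hence
\begin{equation}\label{eq:esglue}
ES\big(\Psi(\omega',\omega'')\big)=(\dv\Psi)(\omega',\omega'')=c\,\big(|\omega^\ell|-|\omega'^\ell|-|\omega''^\ell|\big).
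\end{equation}
Put $R_i=ES(\zeta_i)-c|\omega_i^\ell|$, a cyclic polynomial in $x_i,y_i$. In genus two,
\[
ES(\sigma_\psi(2))=c|\omega^\ell|+R_1+R_2.
\]
The map $ES$ is equivariant and vanishes on $\m_2(2\ell)$ \cite{es}. So $R_1+R_2$ is $\Sp$-invariant by Proposition \ref{prop:inN}. Apply $(u,x_2)\in\spl(H_2)$ for $u=x_1,y_1$, and collect the terms with exactly one letter from the second handle. This shows that both cyclic derivatives of $R_1$ vanish, so $R_1=0$. The theorem follows from \eqref{eq:esglue} by induction on $g$.
\end{proof}

\section{Questions}

Theorem \ref{th:normalizer}(i) leaves the genera $2\le g\le\ell+2$ open, although for $\ell=3$ they are covered by \cite{mss}. By part (ii), the only possible additional elements lie in the stable Johnson image. We have not been able to exclude them.

\begin{question}
Is $\NN_g\cap\m_g^\st=\m_g$ for all $g\ge2$? More strongly, is $\m_g^\st=\m_g$ for $g\ge3$?
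\end{question}

In support of this, Proposition \ref{prop:handle} shows that, in every degree, all non-trivial isotypical components of $\m_g^\st$ already lie in $\m_{g+1}$.

Let $\mathfrak j_{g,1}\subset\h_g$ be the ideal of derivations that vanish modulo $\omega$. In \cite[Question 7.2]{mss} it is asked whether $ES(\sigma_{2k+1}(g))$ lies in $ES(\mathfrak j_{g,1})$, and this is proved there for $k=1$. Theorem \ref{th:es} turns that question into the following one, which has no arithmetic in it.

\begin{question}
Does $|\omega^{2k+1}|$ lie in $ES(\mathfrak j_{g,1})$ for $k\ge2$ and $g\ge2$?
\end{question}

\end{document}
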